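\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RHO}{\varrho}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\SPT}{spt}
\DeclareMathOperator{\SL}{sl}
\DeclareMathOperator{\DIST}{dist}
\numberwithin{equation}{section}

\title[Pressureless Gas Dynamics in Any Dimension]{Global Existence for the
Pressureless Gas Dynamics Equations in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In one space dimension, the pressureless gas dynamics equations have global
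weak solutions for general measure data of finite energy, given by sticky
particle dynamics. In higher dimensions sticky solutions need not exist, by
an example of Bressan and Nguyen. We prove that global weak solutions
nevertheless exist in every dimension, for every initial probability measure
and every square integrable initial velocity. They carry no defect measure,
they conserve the kinetic energy locally, and their velocity stays in any
open convex set that contains the initial velocities. The same construction
gives dissipative solutions, which satisfy the entropy inequalities for all
convex functions whose Hessians obey a prescribed ellipticity ratio.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The pressureless gas dynamics equations
\begin{equation}\label{E:PGD}
  \left.\begin{aligned}
    \partial_t\RHO+\DIV(\RHO v)&=0\\
    \partial_t(\RHO v)+\DIV(\RHO v\otimes v)&=0
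  \end{aligned}\right\}
  \quad\text{in $[0,\infty)\times\R^d$}
\end{equation}
are the balances of mass and momentum for a cloud of dust on which no force
acts. At time $t$ the dust is distributed according to a probability measure
$\RHO_t$ and moves with the velocity field $v(t,\cdot)$. We study the Cauchy
problem in any dimension $d\ge1$. The data are a Borel probability measure
$\bar\RHO$ and a velocity $\bar v\in L^2(\bar\RHO;\R^d)$, with no further
assumptions.

Smooth solutions transport each particle along the straight line
$y+t\bar v(y)$. Once these lines cross, several velocities may be present at
one point. Their covariance then appears as an additional stress in the
momentum equation, and some interaction between the particles is needed to
remove it. An admissible interaction should not create kinetic energy. This
is the case $S(v)=|v|^2$ of the entropy inequalities
\begin{equation}\label{E:ENT}
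  \partial_t\big(\RHO S(v)\big)+\DIV\big(\RHO S(v)v\big)\le0,
  \quad\text{$S$ convex,}
\end{equation}
considered by Bouchut \cite{Bo}. The classical choice of interaction, which
goes back to Zeldovich \cite{Ze}, is that colliding particles stick together.

For $d=1$ this choice leads to a complete theory. We refer to \cite{ERS,BG}
for existence and to \cite{HW,HK} for uniqueness. Natile and Savar\'e
\cite{NS} obtained the sticky solution by projecting the free motion onto the
cone of monotone maps. Cavalletti, Sedjro, and Westdickenberg \cite{CSW1}
proved directly that this projection gives a global weak solution whenever
$\bar\RHO$ has finite second moment and $\bar v\in L^2(\bar\RHO)$.

For $d\ge2$, Bressan and Nguyen \cite{BN} found data that have no sticky
solution, even for a short time. Two lines of work are closest to ours. The
first relaxes the notion of solution. The time discretization of \cite{CSW2}
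applies to general data, and its limits are measure-valued solutions; see
\cite{GRSW} for weak-strong uniqueness in a class of this kind. Bianchini and
Daneri \cite{BD} introduced a compact class of dissipative measures on paths.
It is nonempty for all data, but its elements may have several velocities at
one point. They proved that for a comeager set of data, in the weak topology
of measures on phase space, the class consists of a single free flow without
collisions. For those data one has a weak solution of \eqref{E:PGD}.

The second line uses convex integration. Carrillo, Feireisl, Gwiazda, and
\'Swierczewska-Gwiazda \cite{CFGS} work on the torus of dimension two or
three, with a positive density $\bar\RHO\in C^2$. For $\bar v\in C^3$ they
construct weak solutions, with no energy inequality. They also show that
\emph{some} bounded $\bar v$ admits infinitely many solutions satisfying the
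energy inequality. Riemann data are treated in \cite{HSW}, and flows with
special symmetry in \cite{AL,CHT}. To our knowledge, the existence of weak
solutions for general data has remained open for $d\ge2$.

In this paper we extend the existence statement of \cite{CSW1} to all
dimensions. Theorem~\ref{T:MAIN} provides, for \emph{all} data
$(\bar\RHO,\bar v)$, a global distributional solution of \eqref{E:PGD} that
satisfies the local energy balance with equality. The solution is bounded in
velocity if $\bar v$ is, and it agrees with the free flow outside the region
influenced by crossing streams. The proof starts from the observation that
countably many point masses can pass through each other without producing any
stress, because they meet only at countably many times. We therefore split
the trajectories, infinitely often, until all mass in that region travels on
countably many lines. Splitting requires energy, but the amount can be made
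as small as we like. Crossing streams contain a definite amount of energy in
their relative motion. We extract some of it, and small auxiliary masses
carry it to the points where it is needed.

These solutions are not sticky, which by \cite{BN} cannot be avoided in
general, and we claim no uniqueness. In Section~\ref{S:CE} we show that for
any finite $\Lambda$ one can instead impose \eqref{E:ENT} simultaneously for
all $S$ with $I\le\nabla^2S\le\Lambda I$. We also show that, for each fixed
$\bar\RHO$ and generic $\bar v$, no restriction on the Hessian is needed.

\section{Splitting of Trajectories}\label{S:ST}

We first replace a straight trajectory by a random polygon with vertices on
lattices, in such a way that momentum is conserved at each vertex.
Probabilities should be read as mass fractions.

Let $(\mathcal A,\mathfrak m)$ be a standard Borel probability space of
labels. Suppose that the following objects are given as Borel functions of
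$a\in\mathcal A$: an affine path $L(t)=y+tw$ in $\R^d$, times
$t_0>t_1>\cdots$ decreasing to some $\tau\ge0$, and positive rational numbers
$h_0,h_1,\dots$. We put
\begin{equation}\label{E:EPS}
  \eps_k:=\frac{\sqrt d\,h_{k-1}}{t_{k-1}-t_k}\quad(k\ge1),
  \qquad r_k:=\sum_{i>k}\eps_i\quad(k\ge0),
\end{equation}
and assume that $r_0\le1$. We write $[x]_h$ for the point of $h\Z^d$ obtained
by rounding each coordinate of $x$ to the nearest multiple of $h$, upwards in
case of a tie.

\begin{theorem}\label{T:SPLIT}
There exist a random label $a$ with law $\mathfrak m$ and a random path
\begin{equation}\label{E:PATH}
  X(t)=L(t)+\sum_{k\ge1}(t-t_k)_+\,\xi_k,\qquad|\xi_k|\le\eps_k,
\end{equation}
such that the points $x_k:=X(t_k)$ have the following properties.
\begin{enumerate}[\rm(i)]
\item $x_k\in h_k\Z^d$ for all $k\ge0$.
\item $\E[\xi_k\mid a,x_k,x_{k+1}]=0$ for all $k\ge1$.
\item $\PR\big(x_0=[L(t_0)]_{h_0}\mid a\big)\ge4^{-d}$ for a.e.\ label with
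$t_0r_1\le h_0/4$.
\end{enumerate}
\end{theorem}

\begin{remark}
The path equals $L$ up to time $\tau$ and is affine after time $t_1$. The
rounding below uses the cloud-in-cell weights of particle methods. It makes
the velocity a martingale forward in time, whereas for the dissipative
solutions of \cite{BD} it is a martingale backward in time. Interactions
accumulating at an initial time also drive the examples in \cite{BN}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:SPLIT}]
The proof has three steps.
\medskip

{\bf Step~1.} Let $\chi(x):=\prod_{i=1}^d(1-|x^i|)_+$. For $x\in\R^d$ and
$h>0$, the numbers $\chi((x-q)/h)$, $q\in h\Z^d$, form a probability
distribution with mean $x$, supported within distance $\sqrt d\,h$ of $x$. To
any sequence $(x_k)_{k\ge0}$ we associate
\[
  w_k:=\frac{x_k-x_{k+1}}{t_k-t_{k+1}},\qquad
  \hat x_{k-1}:=x_k+(t_{k-1}-t_k)w_k,
\]
\[
  \xi_k:=w_{k-1}-w_k=\frac{x_{k-1}-\hat x_{k-1}}{t_{k-1}-t_k}.
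\]
Fix a label and an integer $N$. Set $x_k:=L(t_k)$ for $k\ge N$. For
$k=N,\dots,1$ in turn, choose $x_{k-1}\in h_{k-1}\Z^d$ at random by the rule
\begin{equation}\label{E:RULE}
  \PR(x_{k-1}=q\mid x_k,x_{k+1})=\chi\big((\hat x_{k-1}-q)/h_{k-1}\big).
\end{equation}
For $k<N$ we then have
\begin{equation}\label{E:BOUNDS}
  x_k\in h_k\Z^d,\quad|\xi_{k+1}|\le\eps_{k+1},\quad|w_k-w|\le r_k,
  \quad|x_k-L(t_k)|\le t_kr_k.
\end{equation}
In particular, $x_k$ lies in a finite set $F_k(a)\subset\Q^d$ independent of
$N$.
\medskip

{\bf Step~2.} We let $N\to\infty$. For a finite word
$\mathbf q=(q_0,\dots,q_n)$ with letters in $\Q^d$, let $p^N_{\mathbf q}(a)$
be the probability that $(x_0,\dots,x_n)=\mathbf q$. There are countably many
words, so along a subsequence every $p^N_{\mathbf q}$ converges weakly* in
$L^\infty(\mathfrak m)$ to some $p_{\mathbf q}\ge0$. For $N>n+1$ we have
\[
  \sum_{q\in F_0(a)}p^N_{(q)}(a)=1,\qquad
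  \sum_{q\in F_{n+1}(a)}p^N_{(\mathbf q,q)}(a)=p^N_{\mathbf q}(a).
\]
Moreover, $p^N_{\mathbf q}$ vanishes on the set of labels for which
$\mathbf q$ violates one of the conditions \eqref{E:BOUNDS} involving only
$x_0,\dots,x_n$. For $k<n$, the rule \eqref{E:RULE} is a linear identity
between the laws of $(x_{k-1},x_k,x_{k+1})$ and $(x_k,x_{k+1})$.

The space $\mathcal A$ splits into countably many Borel sets on which
$F_0,\dots,F_{n+1}$ are constant. On each of them, the relations just listed
involve finite sums with bounded Borel coefficients independent of $N$. Hence
they hold a.e.\ for the limits $p_{\mathbf q}$. By Kolmogorov's extension
theorem, the $p_{\mathbf q}(a)$ are the marginals of a law on sequences in
$\Q^d$, depending measurably on $a$. Under this law \eqref{E:RULE} and
\eqref{E:BOUNDS} hold for all $k$. We take it as the conditional law of
$(x_k)$ given $a$.
\medskip

{\bf Step~3.} Define $X$ by \eqref{E:PATH}. Since $w_k\to w$, we have
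$w_k=w+\sum_{i>k}\xi_i$, which is the slope of $X$ on $(t_{k+1},t_k)$. Thus
$X(t_k)-x_k$ is independent of $k$. It tends to zero by \eqref{E:BOUNDS}, so
$X(t_k)=x_k$. Now (i) and (ii) follow from \eqref{E:BOUNDS} and
\eqref{E:RULE}. Finally, $|\hat x_0-L(t_0)|\le t_0r_1$. If this bound is at
most $h_0/4$, then each coordinate of $\hat x_0-[L(t_0)]_{h_0}$ has modulus
at most $3h_0/4$, and \eqref{E:RULE} gives (iii).
\end{proof}

\section{Energy Conserving Solutions}\label{S:ECS}

Fix data $(\bar\RHO,\bar v)$ and an open convex set $K\subset\R^d$ with
$\bar v\in K$ almost everywhere. The choice $K=\R^d$ is allowed. We use a
Borel representative of $\bar v$ with all its values in $K$.

Consider a narrowly continuous curve $(\RHO_t)_{t\ge0}$ of probability
measures with $\RHO_0=\bar\RHO$, and a Borel vector field $v$. For a function
$S$ on $\R^d$ and $\varphi\in C^1_c([0,\infty)\times\R^d)$ we define the
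production
\[
  \Pi_S(\varphi):=-\int\varphi(0,\cdot)S(\bar v)\,d\bar\RHO
  -\int_0^\infty\!\!\int(\partial_t\varphi+v\cdot\nabla\varphi)S(v)
  \,d\RHO_t\,dt,
\]
whenever the integrals converge absolutely. We call $(\RHO,v)$ a \emph{weak
solution} of \eqref{E:PGD} if $\int|v|^2\,d\RHO_t$ is essentially bounded in
$t$ and $\Pi_S=0$ for all affine $S$. Inequality \eqref{E:ENT} means that
$\Pi_S(\varphi)\le0$ for all $\varphi\ge0$. Both notions include the initial
data.

For a finite measure $\nu$ on velocity space, we denote its mass by $|\nu|$
and call
\[
  e(\nu):=\inf_{c\in\R^d}\int|w-c|^2\,\nu(dw)
\]
its \emph{heat}. If $\nu\ne0$ has finite second moment, the infimum is
attained at the mean of $\nu$. By a \emph{line} we mean the graph of an
affine path. The slope of the line through $z'=(t',x')$ and $z=(t,x)$, where
$t'<t$, is $\SL(z',z):=(x-x')/(t-t')$.

The free flow is given by $L_t(y):=y+t\bar v(y)$ and
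$\sigma_t:=L_t\#\bar\RHO$, where $\#$ denotes the push-forward. By
disintegration, there is a Borel family of probability measures
$\kappa_{t,x}$ on $K$, with finite second moments, such that
\begin{equation}\label{E:DIS}
  (L_t,\bar v)\#\bar\RHO=\sigma_t(dx)\,\kappa_{t,x}(dw)
\end{equation}
for a.e.\ $t$. Let $u(t,x)\in K$ be the mean of $\kappa_{t,x}$. The crossing
of streams is recorded by the locally finite measure
$D:=e(\kappa_{t,x})\,\sigma_t(dx)\,dt$ on $[0,\infty)\times\R^d$.
Equivalently,
\begin{equation}\label{E:D}
  D(A)=\int_0^\infty\!\!\int\mathbf 1_A(t,L_t(y))\,
  |\bar v(y)-u(t,L_t(y))|^2\,\bar\RHO(dy)\,dt.
\end{equation}
The region that can be reached from its support with velocities in $K$ is
\[
  U:=\SPT D+C,\qquad C:=\{(s,sw)\colon s>0,\ w\in K\}.
\]

\begin{lemma}\label{L:U}
The set $U$ is open in $(0,\infty)\times\R^d$, and $\overline U+C\subset U$.
There is a Borel function $\tau\colon\R^d\to[0,\infty]$ such that
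$(t,L_t(y))\in U$ if and only if $t>\tau(y)$. We have
\begin{equation}\label{E:FREE}
  \bar v(y)=u(t,L_t(y))
  \quad\text{for $dt\otimes\bar\RHO$-a.e.\ $(t,y)$ with $t\le\tau(y)$.}
\end{equation}
The measure $D$ is concentrated on $U$ and vanishes on every line.
\end{lemma}

\begin{proof}
Since $C$ is an open convex cone, $U$ is open and $U+C\subset U$. Given
$z\in\overline U$ and $c\in C$, choose $z'\in U$ so close to $z$ that
$c+z-z'\in C$. This shows that $z+c\in U$. Hence a free path that meets
$\overline U$ lies in $U$ at all later times, and we can take for $\tau(y)$
the infimum of the rational $t>0$ with $(t,L_t(y))\in U$.

For $t<\tau(y)$ the point $(t,L_t(y))$ is outside $\overline U$, which
contains $\SPT D$. Since the graph of $\tau$ is negligible, \eqref{E:D}
implies \eqref{E:FREE}, and then also that $D$ is concentrated on $U$.
Finally, consider a line of slope $w$. Any free path with $\bar v(y)\ne w$
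meets it at most once. Therefore $\kappa_{t,x}=\delta_w$ for
$\sigma_t\,dt$-a.e.\ point of the line.
\end{proof}

Our main result is the following.

\begin{theorem}[Global Existence]\label{T:MAIN}
Let $d\ge1$, let $\bar\RHO$ be a Borel probability measure on $\R^d$, and let
$\bar v\in L^2(\bar\RHO;\R^d)$ take values in an open convex set
$K\subset\R^d$. Then \eqref{E:PGD} has a global weak solution $(\RHO,v)$ with
data $(\bar\RHO,\bar v)$ and with the following properties.
\begin{enumerate}[\rm(i)]
\item The velocity takes values in $K$, and $|v|^3$ is locally integrable on
$[0,\infty)\times\R^d$ with respect to $\RHO_t\,dt$.
\item Outside $U$, the solution coincides with the free flow $(\sigma,u)$.
Inside $U$, every $\RHO_t$ is purely atomic.
\item The local energy balance
\[
  \partial_t(\RHO|v|^2)+\DIV(\RHO|v|^2v)=0
\]
holds in the sense that $\Pi_{|\cdot|^2}=0$, and
$\int|v|^2\,d\RHO_t=\int|\bar v|^2\,d\bar\RHO$ for a.e.\ $t$.
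\end{enumerate}
\end{theorem}

\begin{remark}
If $\bar v$ is bounded, we can take for $K$ a ball and obtain
$|v|<\|\bar v\|_\infty+\eps$ for any prescribed $\eps>0$. If $\bar v$ has
Lipschitz constant $M$, then $L_t$ is injective for $t<1/M$. Thus
$U\subset\{t>1/M\}$, and up to time $1/M$ our solution is the classical one.
\end{remark}

The proof needs three lemmas, in which we assume that $U\ne\varnothing$. The
first assigns to each part of $U$ two sources of heat in its past, which are
seen from there in different directions. We write $2B$ for the ball with the
same center as $B$ and twice the radius.

\begin{lemma}\label{L:SOURCE}
There is a countable Borel partition $(O_n)$ of $U$, locally finite in $U$,
with the following property. For each $n$ there are a compact convex set
$K_n\subset K$ and a number $c_n>0$, and for each $j=(n,i)$, $i=1,2$, there
are a time $s_j$, a closed ball $B_j$ of positive radius, and a number
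$H_j>0$, such that:
\begin{enumerate}[\rm(a)]
\item $\{s_j\}\times B_j\subset U$.
\item The set $A_j:=\{y\colon L_{s_j}(y)\in B_j,\ \bar v(y)\in K_n\}$
satisfies
\[
  \int_{A_j}|\bar v-f\circ L_{s_j}|^2\,d\bar\RHO\ge H_j
  \quad\text{for all Borel maps $f\colon\R^d\to\R^d$.}
\]
\item If $z\in O_n$ and $z_i\in\{s_{(n,i)}\}\times2B_{(n,i)}$ for $i=1,2$,
then $z$ is strictly later than both $z_i$, the slopes $\SL(z_i,z)$ lie in
$K_n$, and $|\SL(z_1,z)-\SL(z_2,z)|\ge c_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z\in U$. The open set $z-C$ meets $\SPT D$. By Lemma~\ref{L:U}, the set
$\SPT D\cap U\cap(z-C)$ therefore has positive $D$-measure and is not
contained in a line. Choose in it a point $z_1$, and then a point $z_2$ off
the line through $z_1$ and $z$. The slopes $\SL(z_i,z)$ are distinct elements
of $K$. By continuity, we find an open neighborhood $O\subset U$ of $z$ and
compact cylinders $I_i\times B_i\subset U$ centered at $z_i$, strictly
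earlier than $O$, such that the slopes from $I_1\times2B_1$ to $O$ and from
$I_2\times2B_2$ to $O$ lie in two disjoint compact subsets of $K$.

Since $D(I_i\times B_i)>0$, there is a time $s_i\in I_i$ at which
\eqref{E:DIS} holds and $\kappa_{s_i,x}$ is not a Dirac measure for a set of
$x\in B_i$ of positive $\sigma_{s_i}$-measure. Exhaust $K$ by an increasing
sequence of compact convex sets whose interiors cover $K$. A sufficiently
large member $K'$ contains all the slopes above and satisfies
\[
  H_i:=\int_{B_i}e(\kappa_{s_i,x}|_{K'})\,\sigma_{s_i}(dx)>0,\qquad i=1,2.
\]
By \eqref{E:DIS}, this implies (b). We have thus covered $U$ by open sets $O$
for which (a)--(c) can be achieved. It remains to take a countable, locally
finite refinement of this cover and to make its members disjoint.
\end{proof}

The second lemma says that a collision with positive heat can emit any
sufficiently small family of particles.

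\begin{lemma}\label{L:EMIT}
For every compact convex $K'\subset K$ there is $\alpha>0$ with the following
property. Let $\nu,\beta$ be finite measures on $K'$ with $e(\nu)>0$ and
$|\beta|\le\alpha e(\nu)$. Then $p:=|\beta|/|\nu|\le1/2$, and there is an
affine map $T$ with
\begin{equation}\label{E:RANGE}
  T(K')\subset\{w\in K\colon\DIST(w,K')\le1\}
\end{equation}
such that $\nu':=\beta+(1-p)\,T\#\nu$ has the same mass, mean, and heat as
$\nu$.
\end{lemma}

\begin{proof}
Let $R$ be the diameter of $K'$ and let $\bar w\in K'$ be the mean of $\nu$.
We require $2\alpha R^2\le1$. Since $e(\nu)\le R^2|\nu|$, we have
$p\le\alpha R^2\le1/2$. For $\lambda\ge0$ put
\begin{equation}\label{E:T}
  T(w):=\bar w'+\lambda(w-\bar w),\qquad
  \bar w':=\bar w-\frac1{|\nu|-|\beta|}\int(w-\bar w)\,\beta(dw).
\end{equation}
Then $\nu'$ has mass $|\nu|$ and mean $\bar w$, and
$|\bar w'-\bar w|\le pR/(1-p)\le2\alpha R^3$. Its heat is
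\begin{equation}\label{E:HEAT}
  e(\nu')=e'+(1-p)\lambda^2e(\nu),
\end{equation}
where
\[
  e':=\int|w-\bar w|^2\,\beta(dw)+(|\nu|-|\beta|)|\bar w'-\bar w|^2
  \le2R^2|\beta|\le2\alpha R^2e(\nu).
\]
We obtain $e(\nu')=e(\nu)$ by choosing $\lambda^2=(1-e'/e(\nu))/(1-p)$. As
$\alpha\to0$, we have $\lambda\to1$ and $\bar w'-\bar w\to0$, uniformly in
$\nu$ and $\beta$. For small $\alpha$ the map $T$ is therefore so close to
the identity on $K'$ that \eqref{E:RANGE} holds.
\end{proof}

We now reserve a fraction of the mass for each source. Throughout, $n$
denotes the first component of the index $j$. Let $K_n'\subset K$ be the
closed $r$-neighborhood of $K_n$, for some $r\in(0,1]$ depending on $n$. Put
$R_n:=2+\max_{K_n}|w|$, and fix numbers $\theta_j>0$ with
\begin{equation}\label{E:THETA}
  \sum_j\theta_jR_n^3\le1.
\end{equation}
Our random label is $a=(Y,J)$. Here $Y$ has law $\bar\RHO$, and given $Y=y$
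we set $J=j$ with probability $\theta_j\mathbf 1_{A_j}(y)$ and $J=0$ with the
remaining probability. We define
\[
  g_j:=4^{-d-1}\theta_jH_j.
\]
The point of the third lemma is that the lower bounds $g_j$ on the available
heat do not depend on the upper bounds $b_n$ on the cost of splitting.

\begin{lemma}\label{L:COST}
For any positive numbers $b_n$ there is a random path $X$ with the following
properties.
\begin{enumerate}[\rm(a)]
\item If $\tau(Y)=\infty$, then $J=0$ and $X(t)=L_t(Y)$. Otherwise $X$ is as
in Theorem~\ref{T:SPLIT}, with $L(t)=L_t(Y)$ and $\tau=\tau(Y)$. All $t_k$
are rational, except that $t_0=s_j$ if $J=j$.
\item The velocity of $X$ lies in $K$, and in $K_n'$ if $J=j$. We have
$(t,X(t))\in U$ for all $t>\tau(Y)$.
\item The purely atomic measure
\[
  \mu:=\E\sum_{k\ge1}|\xi_k|^2\delta_{(t_k,x_k)}
\]
on $U$ satisfies $\mu(O_n)\le b_n$ for all $n$. (The sum is empty if
$\tau(Y)=\infty$.)
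\item On the event $J=j$, the point $X(s_j)$ lies in a finite set
$Q_j\subset2B_j$, and the measures
\[
  \nu_{j,q}:=\PR\big(J=j,\ X(s_j)=q,\ \dot X(s_j)\in\cdot\,\big)
\]
satisfy $\sum_{q\in Q_j}e(\nu_{j,q})\ge g_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the parameters and then verify the claims.
\medskip

{\bf Step~1.} By local finiteness and a partition of unity, there is a
continuous function $b\colon U\to(0,\infty)$ with $b\le b_n$ on $O_n$. For
each $j$, Lemma~\ref{L:SOURCE}(a) allows us to choose a rational
$s_j'\in(0,s_j)$ and a number $\eta_j\in(0,1]$ such that the compact set
\[
  G_j:=\big\{\big(s_j',\,x-(s_j-s_j')w+x'\big)\colon
  x\in B_j,\ w\in K_n,\ |x'|\le\eta_js_j\big\}
\]
lies in $U$. We take $\eta_j$ so small that, in addition, the closed
$\eta_j$-neighborhood of $K_n$ lies in $K_n'$, the radius of $B_j$ is at
least $\eta_js_j$, and $\theta_j\eta_j^2\le g_j$.

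For a label $(y,j)$ with $y\in A_j$ we put $\eta:=\eta_j$, $t_0:=s_j$, and
$t_1:=s_j'$. Since $(t_1,L_{t_1}(y))\in G_j$, we have $\tau(y)<t_1$. For a
label $(y,0)$ with $\tau(y)<\infty$ we put
$\eta:=\frac12\min\{1,\DIST(\bar v(y),\R^d\setminus K)\}$ and let $t_0$ be
the first rational larger than $\tau(y)$, in a fixed enumeration of $\Q$. In
both cases we write $\tau=\tau(y)$, and each remaining time $t_{k+1}$ is the
first rational in $(\tau,(\tau+t_k)/2)$.

The closed ball of radius $\eta$ around $\bar v(y)$ lies in $K$, and
$(\tau,L_\tau(y))\in\overline U$. By Lemma~\ref{L:U}, the compact sets
\[
  N_t:=\big\{(t,x)\colon|x-L_t(y)|\le\eta(t-\tau)\big\},\qquad t>\tau,
\]
are therefore contained in $U$. Let $\gamma_k>0$ be the minimum of $b$ on
$N_{t_k}$, with one exception: for a label $(y,j)$, let $\gamma_1$ be the
minimum on the larger set $G_j$. Choose $h_0,h_1,\dots$ in turn as the
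largest reciprocals of positive integers for which the numbers \eqref{E:EPS}
satisfy
\[
  \eps_k\le2^{-k}\eta,\quad\eps_k^2\le2^{-k}\gamma_k\quad(k\ge1),
  \qquad t_0\eps_k\le2^{-k-1}h_0\quad(k\ge2).
\]
All these choices are Borel in the label. They give $r_0\le\eta\le1$ and
$t_0r_1\le h_0/4$. For labels $(y,j)$, the mesh size $h_0$ depends only on
$j$. We apply Theorem~\ref{T:SPLIT} conditionally on $\tau(Y)<\infty$, and
let $X$ be the free path otherwise.
\medskip

{\bf Step~2.} Claim (a) holds by construction. The velocity of $X$ differs
from $\bar v(Y)$ by at most $\eta$, so $(t,X(t))\in N_t$ for $t>\tau$, which
proves (b). If $(t_k,x_k)\in O_n$, then
$|\xi_k|^2\le2^{-k}b(t_k,x_k)\le2^{-k}b_n$. Summing over $k$ gives (c). The
measure $\mu$ is atomic because it is concentrated on $\Q\times\Q^d$.

On the event $J=j$ we have $|X(s_j)-L_{s_j}(Y)|\le\eta_js_j$, so $X(s_j)$
lies in $Q_j:=h_0\Z^d\cap2B_j$. For any map $f\colon h_0\Z^d\to\R^d$,
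Theorem~\ref{T:SPLIT}(iii) and Lemma~\ref{L:SOURCE}(b) yield
\begin{align*}
  \E\big[|\bar v(Y)-f(X(s_j))|^2;\,J=j\big]
  &\ge4^{-d}\theta_j\int_{A_j}
    \big|\bar v(y)-f\big([L_{s_j}(y)]_{h_0}\big)\big|^2\,\bar\RHO(dy)\\
  &\ge4g_j.
\end{align*}
On the other hand,
$\E[|\dot X(s_j)-\bar v(Y)|^2;\,J=j]\le\theta_j\eta_j^2\le g_j$. By the
triangle inequality in $L^2$, we get
$\E[|\dot X(s_j)-f(X(s_j))|^2;\,J=j]\ge g_j$. Taking for $f(q)$ the mean of
$\nu_{j,q}$, whenever this measure is nonzero, proves (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
We construct a random path $\tilde X$ and let $\RHO_t$ be the law of
$\tilde X(t)$. If $U=\varnothing$, we take $J=0$ and $\tilde X(t)=L_t(Y)$ and
skip the first of the following four steps.
\medskip

{\bf Step~1.} Let $\alpha_n$ be the constant of Lemma~\ref{L:EMIT} for
$K_n'$, and apply Lemma~\ref{L:COST} with
\begin{equation}\label{E:BN}
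  b_n:=\tfrac12\alpha_nc_n^2\min\{g_{(n,1)},g_{(n,2)}\}.
\end{equation}
Write $e_{j,q}:=e(\nu_{j,q})$ and $e_j:=\sum_qe_{j,q}\ge g_j$. For every atom
$z\in O_n$ of $\mu$ we define a probability measure on $K_n$ by
\[
  \omega_z:=\sum_{j\in\{(n,1),(n,2)\}}\ \sum_{q\in Q_j}
  \frac{e_{j,q}}{2e_j}\,\delta_{\SL((s_j,q),z)},
\]
and denote its mean by $\bar w_z\in K_n$. Each of the two sources contributes
mass $1/2$, so Lemma~\ref{L:SOURCE}(c) gives
\[
  e(\omega_z)=\frac12\iint|w-w'|^2\,\omega_z(dw)\,\omega_z(dw')
  \ge\frac{c_n^2}4.
\]
We put
\begin{equation}\label{E:MZ}
  M_z:=\frac{\mu(\{z\})}{e(\omega_z)},\qquad
  \beta_{j,q}:=\frac{e_{j,q}}{2e_j}\sum_{z\in O_n}M_z\,
  \delta_{\SL((s_j,q),z)},
\end{equation}
where the sum runs over the atoms of $\mu$. By \eqref{E:BN},
\[
  |\beta_{j,q}|\le\frac{e_{j,q}}{2g_j}\cdot\frac{4b_n}{c_n^2}
  \le\alpha_ne_{j,q}.
\]
Whenever $e_{j,q}>0$, we can thus apply Lemma~\ref{L:EMIT} to $\nu_{j,q}$ and
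$\beta_{j,q}$. We obtain a map $T_{j,q}$ and a measure $\nu_{j,q}'$.

On each event $\{J=j,\ X(s_j)=q\}$ with $e_{j,q}>0$, we now change the path
after time $s_j$. One of the following alternatives is selected,
conditionally independently of $(Y,X)$.
\begin{itemize}
\item For each atom $z\in O_n$, with probability
$e_{j,q}M_z/(2e_j|\nu_{j,q}|)$, the particle moves on a straight line to $z$.
From there it continues forever with velocity $\bar w_z$.
\item With the remaining probability $1-|\beta_{j,q}|/|\nu_{j,q}|$, it
continues forever with velocity $T_{j,q}(\dot X(s_j))$.
\end{itemize}
All other paths are left as they are. This defines $\tilde X$. On the event
above, the outgoing velocities at time $s_j$ are distributed according to
$\nu'_{j,q}$. The particles sent to $z$ arrive with velocities distributed
according to $M_z\omega_z$. A path is changed only after its last splitting
time $t_1<s_j$. Hence none of the jumps $\xi_k$ is affected, and the
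definition of $\tilde X$ in terms of $\mu$ is not circular.
\medskip

{\bf Step~2.} Let $V_t$ be the right derivative of $\tilde X$. We show that
it is a function of time and position. All velocities lie in $K$. By
Lemmas~\ref{L:U} and~\ref{L:COST}(b), the path $\tilde X$ is free and outside
$U$ for $t\le\tau(Y)$, and inside $U$ for $t>\tau(Y)$.

For $t>\tau(Y)$, each segment of $X$, including the final ray, lies on a line
through two points of the countable set $(\Q\cup\{s_j\}_j)\times\Q^d$. In
particular, $\dot X(s_j)$ takes countably many values on the event $J=j$, so
Step~1 introduces only countably many further lines. We conclude that there
is a deterministic countable family of lines, with slopes in $K$, that
carries all segments of $\tilde X$ in $U$. Enumerate it. For $(t,x)\in U$,
let $v(t,x)$ be the slope of the first line through $(t,x)$, if there is one.
At all other points let $v:=u$.

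Two distinct lines meet at most once, so only countably many points lie on
more than one line of the family. Each path therefore satisfies
$V_t=v(t,\tilde X(t))$ for all but countably many $t>\tau(Y)$. Together with
\eqref{E:FREE}, this gives
\begin{equation}\label{E:MONO}
  V_t=v(t,\tilde X(t))\quad\text{$dt\otimes\PR$-a.e.}
\end{equation}
The curve $\RHO_t$ is narrowly continuous and starts from $\bar\RHO$. We have
also proved (ii).
\medskip

{\bf Step~3.} We check integrability. Let $V^*:=|\bar v(Y)|+1$ if $J=0$, and
$V^*:=R_n$ if $J=j$. Then $|V_t|\le V^*$, and $\E(V^*)^2<\infty$ by
\eqref{E:THETA}. The function $V_t$ equals $\bar v(Y)$ plus the sum of its
jumps in $(0,t]$, and its total variation is at most $1+4V^*$.

For the energy flux we use that fast particles leave a bounded set quickly,
as in the moment lemmas of kinetic theory \cite{LP}. If $J=0$, then
$|V_t-\bar v(Y)|\le1$. If moreover $|\bar v(Y)|\ge2$, the component of $V_t$
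in the direction of $\bar v(Y)$ is at least $|V_t|/3$, so the length of the
path inside the ball $\{|x|\le R\}$ is at most $6R$. If $|\bar v(Y)|<2$, its
length up to time $R$ is at most $3R$. Using \eqref{E:THETA} for $J\ne0$, we
obtain
\begin{equation}\label{E:FLUX}
  \E\int_0^R\mathbf 1_{\{|\tilde X(t)|\le R\}}|V_t|^3\,dt
  \le6R\,\E(V^*)^2+R.
\end{equation}
In view of \eqref{E:MONO}, this completes the proof of (i).
\medskip

{\bf Step~4.} Let $S\in C^2(\R^d)$ have bounded Hessian. Integrating by parts
along each path and using \eqref{E:MONO}, we find
\[
  \Pi_S(\varphi)=\E\sum_{t>0}\varphi(t,\tilde X(t))
  \big(S(V_t)-S(V_{t-})\big).
\]
All integrals and sums converge absolutely by Step~3, and $\Pi_S$ is a finite
signed measure. We sort the jumps into splittings, emissions, and arrivals,
which gives $\Pi_S=\Pi_S^1+\Pi_S^2+\Pi_S^3$ with
\begin{equation}\label{E:PROD}
\begin{aligned}
  \Pi_S^1&=\E\sum_{k\ge1}\big(S(w_k+\xi_k)-S(w_k)
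    -\nabla S(w_k)\cdot\xi_k\big)\,\delta_{(t_k,x_k)},\\
  \Pi_S^2&=\sum_{j,q\colon e_{j,q}>0}\Big(\int S\,d\nu'_{j,q}
    -\int S\,d\nu_{j,q}\Big)\,\delta_{(s_j,q)},\\
  \Pi_S^3&=\sum_zM_z\Big(S(\bar w_z)-\int S\,d\omega_z\Big)\,\delta_z.
\end{aligned}
\end{equation}
Here $w_k$ is the velocity just before time $t_k$. We were allowed to
subtract the linear term in $\Pi_S^1$ because of Theorem~\ref{T:SPLIT}(ii),
since $t_k$, $x_k$, and $w_k$ are functions of $(a,x_k,x_{k+1})$.

If $S$ is affine, all three measures vanish. Thus $(\RHO,v)$ is a weak
solution. For $S=|\cdot|^2$ we have $\Pi_S^1=\mu$. Moreover, $\Pi_S^2=0$ by
Lemma~\ref{L:EMIT}, and $\Pi_S^3=-\sum_zM_ze(\omega_z)\delta_z=-\mu$ by
\eqref{E:MZ}. This is the local energy balance. Finally, summing the jumps up
to time $t$ gives
\begin{equation}\label{E:TOTAL}
  \E S(V_t)=\int S(\bar v)\,d\bar\RHO+\Pi_S\big([0,t]\times\R^d\big),
\end{equation}
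so the total energy is conserved as well.
\end{proof}

\begin{remark}
The initial velocity is attained strongly: by dominated convergence,
$V_t\to\bar v(Y)$ in $L^2(\PR)$ as $t\to0$. Note also that the particles
reserved for one source must themselves be split, with energy from earlier
sources. The construction does not need a first source, because all the $g_j$
are fixed before any mesh size is chosen.
\end{remark}

\section{Convex Entropies}\label{S:CE}

We now turn to \eqref{E:ENT} for entropies other than the energy. For
$\Lambda\ge1$, let $\mathscr S_\Lambda$ be the set of all $S\in C^2(\R^d)$
such that $cI\le\nabla^2S\le\Lambda cI$ for some constant $c>0$. To satisfy
all these inequalities at once, we let the collisions dissipate more energy
than the splittings use. This requires a variant of Lemma~\ref{L:EMIT}.

\begin{proposition}\label{P:EMIT}
For every compact convex $K'\subset K$ and every $\Lambda\ge1$ there is
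$\alpha>0$ with the following property. Let $\nu,\beta$ be as in
Lemma~\ref{L:EMIT}, and define $T$ by \eqref{E:T} with any
$\lambda\in[0,(2\Lambda)^{-1/2}]$. Then $p\le1/2$, the inclusion
\eqref{E:RANGE} holds, $\nu'$ has the same mass and mean as $\nu$, and
$e(\nu')\le e(\nu)/\Lambda$.
\end{proposition}

\begin{proof}
We use the computation in the proof of Lemma~\ref{L:EMIT}. If
$4\Lambda\alpha R^2\le1$, each of the two terms in \eqref{E:HEAT} is at most
$e(\nu)/(2\Lambda)$. For $w\in K'$, the point $\bar w+\lambda(w-\bar w)$ lies
in $K'$ by convexity, and $T(w)$ differs from it by at most $2\alpha R^3$.
This gives \eqref{E:RANGE} for small $\alpha$.
\end{proof}

\begin{theorem}[Global Existence of Dissipative Solutions]\label{T:DISS}
Let $\bar\RHO$, $\bar v$, and $K$ be as in Theorem~\ref{T:MAIN}, and let
$\Lambda\ge1$. Then there is a global weak solution with properties {\rm(i)}
and {\rm(ii)} of that theorem which satisfies \eqref{E:ENT} for all
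$S\in\mathscr S_\Lambda$. For these $S$, the integral $\int S(v)\,d\RHO_t$
agrees a.e.\ with a nonincreasing function of $t$ that starts from
$\int S(\bar v)\,d\bar\RHO$. If $D\ne0$, there is a continuum of such
solutions.
\end{theorem}

\begin{proof}
We repeat the proof of Theorem~\ref{T:MAIN} with three changes. We use
Proposition~\ref{P:EMIT} in place of Lemma~\ref{L:EMIT}, with one value of
$\lambda$ for all $(j,q)$. We divide $b_n$ in \eqref{E:BN} by $\Lambda$. We
put $M_z:=\Lambda\mu(\{z\})/e(\omega_z)$. The estimate
$|\beta_{j,q}|\le\alpha_ne_{j,q}$ is unchanged, and so are Steps~2 and~3 and
formula \eqref{E:PROD}. In particular, we obtain a weak solution.

Let $S\in\mathscr S_\Lambda$, normalized so that $c=1$. Taylor expansion
around $w_k$, around the common mean of $\nu_{j,q}$ and $\nu_{j,q}'$, and
around $\bar w_z$ gives
\begin{gather*}
  \Pi_S^1\le\frac\Lambda2\mu,\qquad
  \Pi_S^2\le\frac12\sum_{j,q\colon e_{j,q}>0}\big(\Lambda e(\nu'_{j,q})
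    -e(\nu_{j,q})\big)\delta_{(s_j,q)}\le0,\\
  \Pi_S^3\le-\frac12\sum_zM_ze(\omega_z)\delta_z=-\frac\Lambda2\mu.
\end{gather*}
Hence $\Pi_S\le0$, and the monotonicity follows from \eqref{E:TOTAL}. If
$D\ne0$, then $U\ne\varnothing$ and some $e_{j,q}$ is positive. By
\eqref{E:HEAT}, the total mass of the signed measure $\Pi_{|\cdot|^2}$ is
then strictly increasing in $\lambda$, so different values of $\lambda$ give
different solutions.
\end{proof}

The solution depends on $\Lambda$, and we do not know whether, for $d\ge2$,
all data admit a weak solution that satisfies \eqref{E:ENT} for every convex
$S$ of at most quadratic growth. The last theorem shows that most velocities
do. In contrast with the generic result of \cite{BD}, the density is
prescribed and the topology is the strong one, but we obtain neither
stickiness nor uniqueness. The use of Baire's theorem with a semicontinuous
defect is familiar from \cite{DS,BD} and, for Besicovitch sets, from
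\cite{Ko}.

We need one classical fact. Let
$\Gamma:=\{\sum_{k\ge1}a_k4^{-k}\colon a_k\in\{0,1\}\}$. Then
\begin{equation}\label{E:BES}
  \text{$\Gamma+s\Gamma$ has Lebesgue measure zero for a.e.\ $s\in\R$.}
\end{equation}
This is Besicovitch's projection theorem for the four-corner Cantor set
$\Gamma\times\Gamma$; see \cite[Chapter~18]{Ma} or \cite{PSS}.

\begin{theorem}[Generic Velocities]
For every Borel probability measure $\bar\RHO$ on $\R^d$, the velocities
$\bar v$ with $D=0$ form a dense $G_\delta$ subset of $L^2(\bar\RHO;\R^d)$.
For these velocities the free flow $(\sigma,u)$ is a weak solution, and
$\Pi_S=0$ for every continuous $S$ of at most quadratic growth.
\end{theorem}

\begin{proof}
If $D=0$, then $u(t,L_t(y))=\bar v(y)$ almost everywhere. The second claim
follows by integrating along free paths, using \eqref{E:FLUX}. We prove the
first in two steps.
\medskip

{\bf Step~1.} Define $\Delta(\bar v):=\int e^{-t}\,dD$. Since $u$ is a
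conditional mean,
\[
  \Delta(\bar v)=\inf_f\int_0^\infty\!\!\int
  \big|\bar v(y)-f(t,y+t\bar v(y))\big|^2\,\bar\RHO(dy)\,e^{-t}dt,
\]
where $f$ ranges over all Borel maps. By density, bounded continuous $f$ give
the same infimum. For such $f$ the integral is continuous in
$\bar v\in L^2(\bar\RHO;\R^d)$. Thus the sets $\{\Delta<1/N\}$ are open, and
by Baire's theorem it suffices to show that they are dense.
\medskip

{\bf Step~2.} Writing each digit in base four as $a+2a'$ with
$a,a'\in\{0,1\}$, we obtain a Borel function $\psi\colon\R\to\Gamma$ with
$r-2\psi(r)\in\Z+\Gamma$ for all $r$. Then
\[
  r+s\psi(r)\in Z_s:=\Z+\Gamma+(2+s)\Gamma.
\]
The set $\{(s,x)\colon x\in Z_s\}$ is closed, and $Z_s$ is a null set for
a.e.\ $s$ by \eqref{E:BES}.

Consider a simple function with values $c_1,\dots,c_m$ on a Borel partition
$E_1,\dots,E_m$ of $\R^d$. For $\eps>0$ and $\zeta\in[0,\eps]^m$ we put
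\[
  \bar v(y):=c_i+\big(\eps\psi(y^1)+\zeta_i\big)(1,0,\dots,0)
  \quad\text{for $y\in E_i$.}
\]
This differs from the simple function by at most $2\eps$. For $y\in E_i$, the
point $L_t(y)$ lies in
\[
  W_i(t):=\big\{x\colon x^1\in Z_{\eps t}+t(c_i^1+\zeta_i)\big\}
\]
and does not depend on $\zeta_l$ for $l\ne i$. If $t>0$ and $Z_{\eps t}$ is
null, it therefore lies in $W_l(t)$ only for a null set of $\zeta_l$. By
Fubini's theorem we can fix $\zeta$ so that, for $dt\otimes\bar\RHO$-a.e.\
$(t,y)$, the point $L_t(y)$ lies in exactly one of the sets $W_l(t)$. Let
$f(t,x):=c_l$ for the least $l$ with $x\in W_l(t)$, and $f(t,x):=0$ if there
is none. This choice shows that $\Delta(\bar v)\le4\eps^2$. Since simple
functions are dense and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} J.~O. Adeleke and T.~M. Leslie, \emph{Unidirectional entropic
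solutions of the pressureless Euler alignment system}, arXiv:2606.11159.

\bibitem{BD} S.~Bianchini and S.~Daneri, \emph{On the sticky particle
solutions to the multi-dimensional pressureless Euler equations},
J. Differential Equations \textbf{368} (2023); arXiv:2004.06557.

\bibitem{Bo} F.~Bouchut, \emph{On zero pressure gas dynamics}, in: Advances
in Kinetic Theory and Computing, World Scientific, 1994, 171--190.

\bibitem{BG} Y.~Brenier and E.~Grenier, \emph{Sticky particles and scalar
conservation laws}, SIAM J. Numer. Anal. \textbf{35} (1998), 2317--2328.

\bibitem{BN} A.~Bressan and T.~Nguyen, \emph{Non-existence and non-uniqueness
for multidimensional sticky particle systems}, Kinet. Relat. Models
\textbf{7} (2014), 205--218.

\bibitem{CHT} G.~Cao, F.~Huang, and G.~Tang, \emph{Radial pressureless Euler
flow: structure and stability of absorption at the origin}, arXiv:2610.16436.

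\bibitem{CFGS} J.~A. Carrillo, E.~Feireisl, P.~Gwiazda, and
A.~\'Swierczewska-Gwiazda, \emph{Weak solutions for Euler systems with
non-local interactions}, J. London Math. Soc. \textbf{95} (2017);
arXiv:1512.03116.

\bibitem{CSW1} F.~Cavalletti, M.~Sedjro, and M.~Westdickenberg, \emph{A
simple proof of global existence for the 1D pressureless gas dynamics
equations}, SIAM J. Math. Anal. \textbf{47} (2015), 66--79.

\bibitem{CSW2} F.~Cavalletti, M.~Sedjro, and M.~Westdickenberg, \emph{A
variational time discretization for compressible Euler equations}, Trans.
Amer. Math. Soc. \textbf{371} (2019); arXiv:1411.1012.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi, Jr., \emph{The Euler
equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009),
1417--1436.

\bibitem{ERS} W.~E, Yu.~G. Rykov, and Ya.~G. Sinai, \emph{Generalized
variational principles, global weak solutions and behavior with random
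initial data for systems of conservation laws arising in adhesion particle
dynamics}, Comm. Math. Phys. \textbf{177} (1996), 349--380.

\bibitem{GRSW} P.~Gwiazda, D.~N. Reynolds, A.~\'Swierczewska-Gwiazda, and
J.~Wo\'znicki, \emph{Weak-strong stability and uniqueness of measure-valued
solutions to (nonlocal) pressureless Euler-type systems}, arXiv:2611.34227.

\bibitem{HSW} F.~Huang, J.~Shi, and Y.~Wang, \emph{Non-uniqueness of
admissible weak solutions to the two-dimensional pressureless Euler system},
J. Differential Equations (2025).

\bibitem{HW} F.~Huang and Z.~Wang, \emph{Well posedness for pressureless
flow}, Comm. Math. Phys. \textbf{222} (2001), 117--146.

\bibitem{HK} R.~Hynd and H.~K. Kim, \emph{Uniqueness of pressureless flow},
arXiv:2610.11927.

\bibitem{Ko} T.~W. K\"orner, \emph{Besicovitch via Baire}, Studia Math.
\textbf{158} (2003), 65--78.

\bibitem{LP} P.-L. Lions and B.~Perthame, \emph{Lemmes de moments, de moyenne
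et de dispersion}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{314} (1992),
801--806.

\bibitem{Ma} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean
Spaces}, Cambridge University Press, 1995.

\bibitem{NS} L.~Natile and G.~Savar\'e, \emph{A Wasserstein approach to the
one-dimensional sticky particle system}, SIAM J. Math. Anal. \textbf{41}
(2009), 1340--1365.

\bibitem{PSS} Y.~Peres, K.~Simon, and B.~Solomyak, \emph{Fractals with
positive length and zero Buffon needle probability}, Amer. Math. Monthly
\textbf{110} (2003), 314--325.

\bibitem{Ze} Ya.~B. Zeldovich, \emph{Gravitational instability: an
approximate theory for large density perturbations}, Astron. Astrophys.
\textbf{5} (1970), 84--89.

\end{thebibliography}

\end{document}
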